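\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\rc}[1]{\left\lVert #1\right\rVert_{\rm rc}}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\slot}{slot}
\DeclareMathOperator{\diag}{diag}

\title{Linear-Sized Spectral Sparsifiers in\\ Deterministic Close-to-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

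\begin{document}
\maketitle

\begin{abstract}
Batson, Spielman and Srivastava proved that every graph has a spectral sparsifier with a linear number of edges. Their algorithm is deterministic but slow, and the fast algorithms found since are randomized. We show that for all fixed $\gamma,\eps>0$, an $\eps$-spectral sparsifier with $O(n)$ edges can be computed deterministically in $O(mn^{\gamma})$ time, for any graph with $n$ vertices, $m$ edges and arbitrary positive weights. The size is $O_\gamma(n/\eps^{C})$ with $C$ depending only on $\gamma$, and has no logarithmic factor. The proof is a fast version of the partial coloring method. It makes each new batch of edges nearly vanish on the top eigenspace of the error accumulated so far, without computing any vector in that eigenspace.
\end{abstract}

\section{Introduction}

This paper asks how quickly a linear-sized spectral sparsifier can be found without random bits. We begin with the known constructions and their link to discrepancy theory, and then explain what has kept the deterministic ones slow.

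\subsubsection*{Spectral Sparsification}

A reweighted subgraph $H$ of a graph $G$ is an $\eps$-spectral sparsifier if their Laplacians satisfy $(1-\eps)L_G\preceq L_H\preceq(1+\eps)L_G$. Spielman and Teng~\cite{ST11} introduced this strengthening of the cut sparsifiers of Bencz\'ur and Karger~\cite{BK15}. Spielman and Srivastava~\cite{SS11} obtained $O(n\log n/\eps^2)$ edges by random sampling. Batson, Spielman and Srivastava~\cite{BSS12} removed the logarithm with a deterministic algorithm that takes $O(mn^3/\eps^2)$ time. Randomized algorithms now reach the same size in nearly linear time for fixed $\eps$~\cite{LS17,JRT24,Vau26}.

\subsubsection*{Discrepancy Minimization}

Reis and Rothvoss~\cite{RR20} observed that linear-sized sparsifiers come from partial colorings. One looks for $x\in[-1,1]^E$ with many entries equal to $-1$ such that multiplying each weight by $1+x(e)$ changes the Laplacian very little, and then repeats. Lau, Wang and Zhou~\cite{LWZ25} found such colorings in polynomial time by a deterministic discrepancy walk. Deterministic polynomial time algorithms have since been given for the Kadison--Singer problem itself~\cite{EJ26,JSS26,Kat26}.

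\subsubsection*{Fast Deterministic Algorithms}

Lau, Wang and Zhou end their paper by asking for fast deterministic algorithms, and point out that the question is open already in the setting of~\cite{BSS12}. Two earlier results are closest to ours. Chuzhoy, Gao, Li, Nanongkai, Peng and Saranurak~\cite{CGL20} compute sparsifiers deterministically in $m^{1+O(1/r)}(\log m)^{O(r^2)}$ time, but only with approximation factor $(\log m)^{O(r^2)}$. Li and Vaughn~\cite{LV26} achieve accuracy $1\pm\eps$ deterministically, in almost-linear time when the graph is dense. They derandomize the sampling of matchings from expanders, and their size bound carries logarithmic factors. Every published deterministic construction of \emph{linear} size that we know takes more than quadratic time in $n$.

\subsubsection*{Obstacles}

There are two separate difficulties. The first is that fast algorithms locate the directions of large error by applying a matrix to a few random vectors. Any short fixed list of vectors can miss these directions, and trying a whole basis takes quadratic time.

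The second is specific to linear size. The last rounds of sparsification act on graphs of constant average degree, where no factor of $\log n$ can be lost. This excludes union bounds over the vertices, the usual use of an expander decomposition, and the separate treatment of each weight class.

\subsection{Our Results}

We overcome both difficulties and obtain linear-sized sparsifiers deterministically, in time $mn^\gamma$ for any constant $\gamma>0$. Input graphs are simple, have no isolated vertices, and have arbitrary positive weights $w_e$.

\subsubsection*{Partial Coloring and Sparsification}

For $x\in\R^E$ write $L_G(x)=\sum_e x(e)w_eb_eb_e^\top$, where $b_{uv}=\one_u-\one_v$. We say that $x$ has \emph{error} $\eta$ if $-\eta L_G\preceq L_G(x)\preceq\eta L_G$.

\begin{theorem}[Fast Deterministic Partial Coloring]\label{t:coloring}
For every $\gamma\in(0,1)$ there are constants $c_\gamma=2^{-O(1/\gamma)}$ and $K_\gamma$ with the following property. Given a graph with $n$ vertices and $m\ge K_\gamma n$ edges, a deterministic algorithm finds in $O_\gamma(mn^\gamma)$ time a vector $x\in[-1,1]^E$ that has $\Omega(m)$ entries equal to $-1$ and error $O((n/m)^{c_\gamma})$.
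\end{theorem}

The error depends only on the average degree. The errors of successive rounds therefore form a geometric series, and we obtain our main result.

\begin{theorem}[Linear-Sized Sparsifiers]\label{t:main}
For every $\gamma\in(0,1)$ there is a constant $C=2^{O(1/\gamma)}$ and a deterministic algorithm that, given a graph with $n$ vertices and $m$ edges and given $\eps\in(0,1)$, computes an $\eps$-spectral sparsifier with $O_\gamma(n/\eps^{C})$ edges in $O_\gamma(mn^\gamma)$ time.
\end{theorem}

\begin{corollary}\label{c:almost}
For fixed $\eps$ and $\gamma$, an $\eps$-spectral sparsifier with $O(n)$ edges can be computed deterministically in $m^{1+o(1)}+O(n^{1+\gamma})$ time.
\end{corollary}

For fixed $\eps$ the size is optimal up to a constant factor. The dependence on $\eps$ is not optimal: we do not reach the exponent $2$ of~\cite{BSS12}.

\subsubsection*{Signing Spread Matrices}

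The proof uses a fast matrix discrepancy algorithm for matrices in which no single summand carries much of any row or column. Let $|M|$ be the \emph{entrywise} absolute value of $M$, and let $\rc{M}$ be the largest row sum or column sum of $|M|$.

\begin{theorem}[Signing Spread Matrices]\label{t:spread}
For every $\beta\in(0,1]$ there is $c=2^{-O(1/\beta)}\le\beta$ such that the following holds for all sufficiently large $N$. Let $A_1,\dots,A_m\in\R^{p\times p}$ with $p\le N$ satisfy
\[
\rc{\textstyle\sum_i|A_i|}\le1\qquad\text{and}\qquad\rc{A_i}\le N^{-\beta}\ \text{ for all }i.
\]
Suppose the $A_i$ together have at most $r\le N$ nonzero entries in each row and in each column. Then a deterministic algorithm finds $s\in\{\pm1\}^m$ with $\norm{\sum_is_iA_i}\le N^{-c}$ in $O(m+prN^{3\beta})$ time.
\end{theorem}

\subsection{Technical Overview}

The proof has three steps. The first proves Theorem~\ref{t:spread} by reducing matrix discrepancy to vector discrepancy. To bound $\norm Y$, we split the rows into $t$ classes and keep only the diagonal blocks of $YY^\top$, scaled by $t$. We thin this product with an explicit expander, as in the derandomized squaring of Rozenman and Vadhan~\cite{RV05}. The new matrix is barely denser than $Y$, and its blocks are smaller by a factor of about $t$. After $O(1/\beta)$ rounds the blocks are so small that it suffices to control individual entries. The whole construction is made before any sign is chosen. The repeated pairing within classes is reminiscent of the algorithms of Blum, Kalai and Wasserman~\cite{BKW03} and Wagner~\cite{Wag02}.

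Theorem~\ref{t:spread} says nothing about a graph of constant degree $\Delta$, where one edge is a constant fraction of a row. The second step, which is the key to linear size, bridges this gap. We sign one matching at a time. Let $S$ be the normalized signed adjacency matrix so far, and $W$ that of the next matching. If $W$ nearly vanishes on the top eigenspace of $S$, then $\norm{S+W}$ exceeds $\norm S$ only by a second-order term. We cannot find this eigenspace, but it is enough to make $S^kWS^k$ small. This matrix is linear in the new signs. When $\Delta^k=n^{\Omega(1)}$ and the graph has no small dense subgraph, the contribution of each edge is spread over polynomially many rows. So Theorem~\ref{t:spread} applies. Two more conditions of the same kind control the smooth eigenvectors of the Laplacian. Local sparsity also plays a role in the polynomial time signing algorithms of~\cite{BL06,MOP20}.

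The third step reduces general graphs to this case. Small dense subgraphs are handled by the algorithm of~\cite{LWZ25}, which we can afford on pieces of size $n^{O(\beta)}$. An expander decomposition is needed only to absorb a polynomially small additive error, so its polylogarithmic loss does not affect the size. For the weights, each weight class is moved to its own set of vertices along a maximum spanning forest. Contracting heavy edges is a standard device, and~\cite{PSZZ26} uses nested partitions to avoid losses across scales.

\section{Background}

We count arithmetic operations, comparisons, square roots and roundings (to an integer or to a power of two) at unit cost.

\subsection{Linear Algebra}

We write $\norm M$ for the operator norm. By the Schur test, $\norm M^2$ is at most the largest row sum of $|M|$ times its largest column sum. In particular $\norm M\le\rc M$. The norm $\rc{\cdot}$ is submultiplicative.

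\begin{lemma}[Pinching]\label{l:pinch}
If $P_1,\dots,P_t$ are orthogonal projections that sum to $I$, then $\norm Y^2\le t\norm{\sum_\pi P_\pi YY^\top P_\pi}$.
\end{lemma}
\begin{proof}
For every $z$ we have $\norm{Y^\top z}^2=\norm{\sum_\pi Y^\top P_\pi z}^2\le t\sum_\pi\norm{Y^\top P_\pi z}^2$.
\end{proof}

\begin{lemma}[Filtering]\label{l:filter}
Let $Z$ be symmetric, and let $P$ be the orthogonal projection onto a span of eigenvectors of $Z$ whose eigenvalues have absolute value at least $\theta>0$. Then $\norm{PMP}\le\theta^{-2k}\norm{Z^kMZ^k}$ for every $M$.
\end{lemma}
\begin{proof}
We have $P=Z^kQ=QZ^k$, where $Q=(Z^\dagger)^kP$ has norm at most $\theta^{-k}$.
\end{proof}

\subsection{Spectral Graph Theory}

Auxiliary graphs may have parallel edges. The \emph{degree} $\deg(v)$ counts edges and ignores weights, while $D_G$ is the diagonal matrix of weighted degrees. If an unweighted graph has conductance at least $\phi$, then Cheeger's inequality says that for every $f$,
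\begin{equation}\label{e:cheeger}
\min_{a\in\R}\sum_v\deg(v)(f(v)-a)^2\le\frac2{\phi^2}\sum_{uv\in E}(f(u)-f(v))^2.
\end{equation}

\begin{theorem}[Expander Decomposition {\cite[Section 6.1]{CGL20}}]\label{t:decomp}
For fixed $r\ge1$, the vertices of an unweighted multigraph with $m$ edges can be partitioned deterministically in $m^{1+O(1/r)}(\log m)^{O(r^2)}$ time so that at least half of the edges lie inside parts, and each part induces a graph of conductance at least $(\log m)^{-O(r^2)}$.
\end{theorem}

The Margulis--Gabber--Galil graph on $\mathbb Z_a\times\mathbb Z_a$ is explicit and $8$-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$; see~\cite[Theorem 8.2]{HLW06}. Since $(5\sqrt2/8)^6<1/2$, its $(6\log_2q)$-th power gives the following.

\begin{lemma}[Explicit Expanders]\label{l:gg}
If $d$ and $q$ are powers of $4$, one can construct in $O(dq^{18}\log q)$ time a symmetric nonnegative integer $d\times d$ matrix $\Gamma$ with row sums $q^{18}$ and $\norm{\one\one^\top-dq^{-18}\Gamma}\le d/q$.
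\end{lemma}

\subsection{Discrepancy}

We use the main theorem of~\cite{LWZ25} for the matrices $w_eL^{\dagger/2}b_eb_e^\top L^{\dagger/2}$, negating its output if necessary.

\begin{theorem}[{\cite[Theorem 1.1]{LWZ25}}]\label{t:lwz}
Given a weighted multigraph with $n$ vertices and $m$ edges, where $m$ exceeds an absolute constant, a deterministic polynomial time algorithm finds $x\in[-1,1]^E$ with $\Omega(m)$ entries equal to $-1$ and error $O(\sqrt{n/m})$.
\end{theorem}

The next two lemmas are standard uses of pessimistic estimators~\cite{Rag88}, and are proved in Appendix~\ref{a:proofs}. In both, the vectors $y_j\in\R^m$ have at most $M$ nonzero entries in total, and $B\ge2\ln(2M)+1$.

\begin{lemma}[Balancing]\label{l:balance}
In $O(m+M)$ time one can find $s\in\{\pm1\}^m$ with $|\langle y_j,s\rangle|\le B\norm{y_j}_2$ for all $j$.
\end{lemma}

\begin{lemma}[Splitting]\label{l:split}
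Let $t\ge2$ be a power of two. Suppose $y_j\ge0$, $\norm{y_j}_1\le\Lambda_j$ and $\norm{y_j}_\infty\le\Lambda_j/(2B^2t)$ for all $j$. In $O((m+M)\log t)$ time one can partition $[m]$ into $t$ classes so that each $y_j$ has sum at most $4\Lambda_j/t$ on each class.
\end{lemma}

\section{Deterministic Signing of Spread Matrices}\label{s:spread}

In this section we prove Theorem~\ref{t:spread}. Section~\ref{s:arcs} builds a sequence of matrices whose entries are polynomials in the signs. Section~\ref{s:norms} bounds the norm of each one in terms of the next.

\subsection{Arcs and Levels}\label{s:arcs}

Let $h=\lceil8/\beta\rceil$. Let $q$ and $t$ be the largest powers of $4$ with $q\le N^{\beta/(20h)}$ and $t\le N^{\beta/5}$. Let $d$ be the smallest power of $4$ with $d\ge rN^\beta$. For $0\le\ell\le h$ set
\[
B=11\ln N,\qquad K=2B^2t,\qquad\rho=qN^{-\beta},\qquad d_\ell=4dq^{19\ell-1},\qquad n_\ell=K(t/4)^{h-\ell}.
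\]
For large $N$ we have $(t/4)^h\ge N$ and $KB\sqrt\rho\le1/q$, and every $d_\ell/t$ is a positive integer power of $4$.

The variables $s_i$ will receive \emph{colors} in $[q]$. An \emph{arc of color $j$} has a row and a column in $[p]$, a \emph{lead variable} $s_i$ of color $j$, and a value
\[
\val(a)=\pm s_i\cdot(\text{a product of variables of colors less than }j).
\]
Level $\ell$ consists of a multiset $\cX_{\ell,j}$ of arcs of color $j$, for each $j\in[q]$. Let $X_{\ell,j}$ be the matrix whose $(u,v)$ entry is the sum of the values of the arcs of $\cX_{\ell,j}$ in row $u$ and column $v$. We maintain three invariants.
\begin{enumerate}
\item[(I1)] Every row and every column contains at most $d_\ell$ arcs of $\cX_{\ell,j}$.
\item[(I2)] In every row, at most $\rho d_\ell$ arcs of $\cX_{\ell,j}$ have the same lead variable.
\item[(I3)] The set $[p]$ is partitioned into blocks of size at most $n_\ell$, and the row and column of each arc of level $\ell$ lie in the same block.
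\end{enumerate}
For $\ell<h$, an entry of $X_{\ell,j}$ is \emph{heavy} if it carries more than $d_\ell/K$ arcs. For $\ell=h$, every entry that carries an arc is heavy. Arcs outside heavy entries are \emph{light}. By (I1) and (I3), every row and column of $X_{\ell,j}$ has at most $K$ heavy entries.

\begin{framed}
\noindent\textbf{Signing Algorithm for Spread Matrices}
\begin{enumerate}
\item Round every entry of every $A_i$ toward zero to a multiple of $1/d$. Represent a rounded entry $\pm z/d$ of $A_i$ by $z$ arcs of value $\pm s_i$. Color the variables by Lemma~\ref{l:split} so that each row and column has at most $d_0=4d/q$ arcs of each color. This is level $0$, with the single block $[p]$.
\item \textbf{For} $\ell=0,\dots,h-1$, with $d'=4d_\ell/t$:
\begin{enumerate}
\item For a color $j$, a column $v$ and a set $\pi$ of rows, let $\cY(j,v,\pi)$ be the set of light arcs of $\cX_{\ell,j}$ in column $v$ with row in $\pi$. Use Lemma~\ref{l:split} to partition $[p]$ into $t$ classes $\pi$ such that $|\cY(j,v,\pi)|\le d'$ always, and each class meets each block in at most $n_{\ell+1}$ indices. These intersections are the new blocks.
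\item Give the arcs of each $\cY(j,v,\pi)$ distinct slots in $[d']$. Let $\Gamma$ be the $d'\times d'$ matrix of Lemma~\ref{l:gg}.
\item For all $j>j'$, $a\in\cY(j,v,\pi)$ and $b\in\cY(j',v,\pi)$, add $\Gamma(\slot a,\slot b)$ arcs to $\cX_{\ell+1,j}$. They have row $\row(a)$, column $\row(b)$, the lead variable of $a$, and value $\val(a)\val(b)$.
\end{enumerate}
\item \textbf{For} $j=1,\dots,q$: the variables of smaller colors are now fixed, so the heavy entries of $X_{0,j},\dots,X_{h,j}$ are linear forms in the variables of color $j$. Fix these variables by applying Lemma~\ref{l:balance} to all of these forms together.
\end{enumerate}
\end{framed}

\begin{lemma}\label{l:inv}
The algorithm is well defined, maintains (I1)--(I3), and runs in $O(m+prN^{3\beta})$ time.
\end{lemma}
\begin{proof}
By (I1), a level has at most $qpd_h\le16prN^{2\beta}$ arcs. So every call to Lemma~\ref{l:balance} or~\ref{l:split} has $M\le N^5$, and our choice of $B$ is valid.

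In Step 1 each row and column has at most $d$ arcs. At most $dN^{-\beta}\le d/(2B^2q)$ of them belong to one variable. Hence Lemma~\ref{l:split} applies with $q$ classes and gives (I1). We get (I2) from $dN^{-\beta}\le\rho d_0$, and (I3) from $n_0\ge N$.

In Step 2(a) we use one vector for each pair $(j,v)$, whose $u$-th entry counts the light arcs of color $j$ at $(u,v)$. Its sum is at most $d_\ell$ and its entries are at most $d_\ell/K$. We also use the indicator vector of each block. Its sum is at most $n_\ell$ and its entries are at most $1\le n_\ell/K$. So Lemma~\ref{l:split} gives the required classes.

In Step 2(c), an arc has at most $q^{18}$ partners of each other color, counted with multiplicity. A row of $\cX_{\ell+1,j}$ arises from at most $d_\ell$ arcs $a$, each with at most $q^{19}$ partners. A column arises from at most $qd_\ell$ arcs $b$, each with at most $q^{18}$ partners of color $j$. This proves (I1), and the same count for rows proves (I2). The indices $\row(a)$ and $\row(b)$ both lie in the old block of $v$ and in the class $\pi$, which proves (I3). Since $j'<j$, the new value has the required form.

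Each new arc stores pointers to $a$ and $b$, so the coefficients in Step 3 take constant time per arc. Variables without arcs are signed arbitrarily. The time is thus $O(m)$ plus $O(\log N)$ per arc.
\end{proof}

\subsection{Norm Bounds}\label{s:norms}

Fix the signs returned by the algorithm. Write $X_{\ell,j}=H_{\ell,j}+Y_{\ell,j}$, where $H_{\ell,j}$ consists of the heavy entries, and define
\[
\nu_\ell=\frac1{qd_\ell}\norm{\sum\nolimits_jX_{\ell,j}}.
\]

\begin{lemma}[Heavy Entries]\label{l:heavy}
$\norm{H_{\ell,j}}\le d_\ell/q$ for all $\ell$ and $j$.
\end{lemma}
\begin{proof}
Consider the linear form of a heavy entry in Step 3. Its coefficient vector has $\ell_1$-norm at most $d_\ell$ by (I1), and $\ell_\infty$-norm at most $\rho d_\ell$ by (I2). So its $\ell_2$-norm is at most $\sqrt\rho\,d_\ell$, and the entry ends with absolute value at most $B\sqrt\rho\,d_\ell$. Hence $\rc{H_{\ell,j}}\le KB\sqrt\rho\,d_\ell\le d_\ell/q$.
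\end{proof}

\begin{lemma}[Light Entries]\label{l:light}
For $\ell<h$, we have $\norm{\sum_jY_{\ell,j}}^2\le(qd_\ell)^2(8/q+8\nu_{\ell+1})$.
\end{lemma}
\begin{proof}
Let $P_\pi$ be the coordinate projection onto class $\pi$, and put $E_{jj'}=\sum_\pi P_\pi Y_{\ell,j}Y_{\ell,j'}^\top P_\pi$. The matrix $|P_\pi Y_{\ell,j}|$ has row sums at most $d_\ell$ and column sums at most $d'$. As $E_{jj}$ is block diagonal with respect to the classes, the Schur test gives $\norm{E_{jj}}\le d_\ell d'$.

For $j>j'$, let $Z_{jj'}$ be the matrix of the arcs created from this pair of colors, so that $X_{\ell+1,j}=\sum_{j'<j}Z_{jj'}$. Take unit vectors $y,z\in\R^p$. Define $\xi_{v,\pi}\in\R^{d'}$ to have entry $\val(a)\,y(\row a)$ in the slot of each $a\in\cY(j,v,\pi)$, and zero in the unused slots. Define $\zeta_{v,\pi}$ in the same way from $j'$ and $z$. Then
\[
y^\top E_{jj'}z=\sum_{v,\pi}\xi_{v,\pi}^\top\one\one^\top\zeta_{v,\pi}\qquad\text{and}\qquad y^\top Z_{jj'}z=\sum_{v,\pi}\xi_{v,\pi}^\top\Gamma\zeta_{v,\pi}.
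\]
By (I1), both $\sum_{v,\pi}\norm{\xi_{v,\pi}}^2$ and $\sum_{v,\pi}\norm{\zeta_{v,\pi}}^2$ are at most $d_\ell$. Lemma~\ref{l:gg} and Cauchy--Schwarz now give
\[
\norm{E_{jj'}-d'q^{-18}Z_{jj'}}\le d_\ell d'/q.
\]
Finally $E_{j'j}=E_{jj'}^\top$, so Lemma~\ref{l:pinch} yields
\[
\norm{\sum\nolimits_jY_{\ell,j}}^2\le t\norm{\sum\nolimits_{j,j'}E_{jj'}}\le t\Big(q\,d_\ell d'+q^2\cdot\frac{d_\ell d'}q+2d'q^{-18}\cdot qd_{\ell+1}\nu_{\ell+1}\Big).
\]
Substituting $td'=4d_\ell$ and $d_{\ell+1}=q^{19}d_\ell$ gives the claim.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{t:spread}}

The last two lemmas give $\nu_h\le1/q$ and $\nu_\ell\le1/q+\sqrt{8/q+8\nu_{\ell+1}}$. If $\nu_{\ell+1}\le16y$ for some $y\in[1/q,1]$, then $\nu_\ell\le y+\sqrt{136y}\le16\sqrt y$. By induction, $\nu_0\le16q^{-2^{-h}}$.

The rounding in Step 1 changes $\sum_is_iA_i$ by at most $r/d\le N^{-\beta}$ in norm. The rounded sum is $d^{-1}\sum_jX_{0,j}$, whose norm is $4\nu_0$. Therefore
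\[
\norm{\sum\nolimits_is_iA_i}\le N^{-\beta}+64q^{-2^{-h}}\le N^{-c}\qquad\text{for }c=\frac{\beta}{40h2^h}\text{ and large }N.\qquad\qed
\]

\section{Partial Coloring of Locally Sparse Graphs}\label{s:local}

We now turn to graphs whose degree may be a constant. For the rest of the paper, fix $\beta\le1/14$, take $c$ from Theorem~\ref{t:spread}, and put $\kappa=c/20$. Let $N$ and $\Delta$ be integers with $\Delta_0\le\Delta\le N^\kappa$, where $\Delta_0$ is a sufficiently large constant depending only on $\beta$. In particular $N$ is large. Let $k$ be the least integer with $\Delta^k\ge N^{5\beta}$, so that $\Delta^k\le N^{6\beta}$. Set
\[
\theta=\Delta^{-\kappa}\ge N^{-\kappa^2}\qquad\text{and}\qquad\tau=N^{-10\kappa}.
\]

\begin{definition}
A loopless multigraph is \emph{locally sparse} if its maximum degree is at most $\Delta$, and for all vertices $u,v$ there are at most $(2\Delta^{3/4})^k$ walks of length $k$ from $u$ to $v$.
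\end{definition}

\begin{theorem}[Coloring Locally Sparse Graphs]\label{t:local}
Let $F$ be locally sparse, with weights in $[1,2]$, minimum degree at least $\Delta/96$, and at most $N/3$ vertices. In $|E(F)|\cdot N^{O(\beta)}$ time one can find $s\in\{-1,0,1\}^{E(F)}$ that is nonzero on at least half of the edges and satisfies, for all $f$,
\[
|f^\top L_F(s)f|\le12\theta\cdot f^\top L_Ff+N^{-\kappa}\cdot f^\top D_Ff.
\]
\end{theorem}

\subsection{Signing One Matching at a Time}

Write $D=D_F$. For an edge $e=uv$ define
\[
\cA_e=w_eD^{-\frac12}(\one_u\one_v^\top+\one_v\one_u^\top)D^{-\frac12}\qquad\text{and}\qquad\cL_e=w_eD^{-\frac12}b_eb_e^\top D^{-\frac12}.
\]
Let $\cA=\sum_e\cA_e$ and $\cL=\sum_e\cL_e=I-\cA$. Put $C_0=192$, $\omega=C_0/\Delta$ and $\Lambda=4C_0^{2k+2}$. All entries of $\cA_e$ and $\cL_e$ have absolute value at most $\omega$, so $\norm{\cA_e}\le\omega$ and $\norm{\cL_e}\le2\omega$.

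\begin{framed}
\noindent\textbf{Partial Coloring of a Locally Sparse Graph}
\begin{enumerate}
\item Partition $E(F)$ greedily into matchings $M_1,\dots,M_{2\Delta}$. Set $S_0=R_0=0$ and $g_0=0$.
\item \textbf{For} $j=1,\dots,2\Delta$:
\begin{enumerate}
\item Call $v$ \emph{frozen} if $|g_{j-1}(v)|\ge\theta\Delta/200$. Remove from $M_j$ every edge with a frozen endpoint, and give these edges $s(e)=0$.
\item Find signs $s(e)$ for $e\in M_j$ by applying Theorem~\ref{t:spread} to the block diagonal matrices
\[
Z_e=\Lambda^{-1}\diag\big(S_{j-1}^k\cA_eS_{j-1}^k,\ \ \cA^k\cL_e\cA^k,\ \ \cA^kR_{j-1}\cL_e\cA^k\big).
\]
\item Let $g'=\sum_{e=uv\in M_j}s(e)w_e(\one_u+\one_v)$. If $\langle g_{j-1},g'\rangle>0$, negate $g'$ and all signs on $M_j$.
\item Let $W_j=\sum_{e\in M_j}s(e)\cA_e$ and $V_j=\sum_{e\in M_j}s(e)\cL_e$. Set
\[
S_j=S_{j-1}+W_j,\qquad R_j=R_{j-1}+V_j,\qquad g_j=g_{j-1}+g'.
\]
\end{enumerate}
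\end{enumerate}
\end{framed}

We write $S,R,g$ for the final values. Thus $g$ is the vector of signed degrees, and
\begin{equation}\label{e:R}
R=D^{-\frac12}L_F(s)D^{-\frac12}=D^{-1}\diag(g)-S.
\end{equation}

\begin{lemma}[The Filtered Matrices Are Spread]\label{l:calls}
Each call to Theorem~\ref{t:spread} is valid and takes $|E(F)|\cdot N^{O(\beta)}$ time. After round $j$, each of the matrices
\[
S_{j-1}^kW_jS_{j-1}^k,\qquad\cA^kV_j\cA^k,\qquad\cA^kR_{j-1}V_j\cA^k
\]
has norm at most $\theta^{2k}\tau$.
\end{lemma}
\begin{proof}
Entrywise, $|S_{j-1}|\le\cA$, and $\cA$ is at most $\omega$ times the unweighted adjacency matrix. Hence $\rc\cA\le C_0$. By local sparsity, every entry of $\cA^k$ is at most $C_0^k\sigma$, where $\sigma=(2\Delta^{-1/4})^k$. Both $|R_{j-1}|$ and $\sum_e|\cL_e|$ are entrywise at most $I+\cA$, and $\rc{I+\cA}\le2C_0$.

Each block of $\Lambda Z_e$ has the form $UQ_eU'$ with $Q_e\in\{\cA_e,\cL_e\}$, where $U$ and $U'$ do not depend on $e$. The bounds above give
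\[
\rc U\le2C_0^{k+1},\qquad\rc{\textstyle\sum_e|Q_e|}\le2C_0,\qquad\rc{U'}\le C_0^k.
\]
So $\rc{\sum_e|Z_e|}\le1$. Moreover, the entries of $|U|$ are at most $2C_0^{k+1}\sigma$, and those of $|U'|$ are at most $C_0^k\sigma$. Since $Q_e$ is supported on two rows and two columns, every row sum and column sum of $|UQ_eU'|$ is at most $2\sigma\Lambda$. Therefore
\[
\rc{Z_e}\le2\sigma\le\Delta^{-k/5}\le N^{-\beta}.
\]
As $M_j$ is a matching, the $Z_e$ together have at most $2(\Delta+1)\Delta^{2k}\le N^{14\beta}\le N$ nonzero entries in each row and column. They can be computed by enumerating walks, and their dimension is at most $N$. So the call is valid and has the stated cost.

The three matrices then have norm at most $\Lambda N^{-c}$, and Step 2(c) does not change this. For large $\Delta_0$ we have $\Lambda\le(2C_0)^{4k}\le\Delta^{4\kappa k}$. Hence
\[
\theta^{-2k}\Lambda N^{-c}\le\Delta^{6\kappa k}N^{-20\kappa}\le N^{36\beta\kappa-20\kappa}\le\tau.\qedhere
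\]
\end{proof}

\begin{lemma}[Signed Degrees]\label{l:degrees}
$|g(v)|\le\theta D(v,v)$ for every $v$, and at least half of the edges receive a nonzero sign.
\end{lemma}
\begin{proof}
A round changes $g_j(v)$ by at most $2$, and it never changes again once $v$ is frozen. So $|g(v)|\le\theta\Delta/200+2\le\theta\Delta/96\le\theta D(v,v)$.

Let $p$ be the number of vertices. Step 2(c) ensures $\norm{g_j}^2\le\norm{g_{j-1}}^2+4p$, so $\norm g^2\le8\Delta p$. The number of frozen vertices is thus at most $8\Delta p\cdot(200/(\theta\Delta))^2$. This is at most $p/400$, because $\theta^2\Delta$ is large. So at most $\Delta p/400$ edges are removed, while $F$ has at least $\Delta p/192$ edges.
\end{proof}

\subsection{Spectral Argument}

We first bound the adjacency part. The triangle inequality would charge $\omega$ to each of the $2\Delta$ matchings. Filtering reduces the charge to about $\omega^2/\theta$.

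\begin{lemma}[Second-Order Growth]\label{l:growth}
$\norm S\le4\theta$ and $\norm R\le5\theta$.
\end{lemma}
\begin{proof}
We show by induction that $\norm{S_j}\le\mu_j:=3\theta+j(\tau+\omega^2/\theta)$. Let $P$ project onto the eigenvectors of $S_{j-1}$ whose eigenvalues have absolute value at least $\theta$. Lemmas~\ref{l:filter} and~\ref{l:calls} give $\norm{PW_jP}\le\tau$. Also $\norm{W_j}\le\omega\le\theta$, since $M_j$ is a matching. For a unit vector $x$, put $y=Px$ and $z=x-y$. Then
\begin{align*}
|x^\top S_jx|&\le\mu_{j-1}\norm y^2+\theta\norm z^2+\tau\norm y^2+2\omega\norm y\norm z+\omega\norm z^2\\
&\le(\mu_{j-1}+\tau+\omega^2/\theta)\norm y^2+3\theta\norm z^2\ \le\ \mu_j,
\end{align*}
where we used $2\omega\norm y\norm z\le(\omega^2/\theta)\norm y^2+\theta\norm z^2$.

Now $2\Delta\tau\le2N^{-9\kappa}\le\theta/2$ and $2\Delta\omega^2/\theta=2C_0^2/(\theta\Delta)\le\theta/2$, so $\mu_{2\Delta}\le4\theta$. The bound on $R$ follows from~\eqref{e:R} and Lemma~\ref{l:degrees}.
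\end{proof}

This bound suffices for vectors of high energy. Smooth vectors need a finer one, which comes from the other two blocks of $Z_e$.

\begin{lemma}[Smooth Vectors]\label{l:smooth}
Let $\Pi$ project onto the eigenvectors of $\cA$ with eigenvalue at least $\frac12$. If $y=\Pi y$, then
\[
|y^\top Ry|\le2\Delta\tau\norm y^2\qquad\text{and}\qquad\norm{Ry}^2\le2\omega\cdot y^\top\cL y+4\Delta\tau\norm y^2.
\]
\end{lemma}
\begin{proof}
Since $\theta\le\frac12$, Lemmas~\ref{l:filter} and~\ref{l:calls} give $\norm{\Pi V_j\Pi}\le\tau$ and $\norm{\Pi R_{j-1}V_j\Pi}\le\tau$. Summing the first bound over $j$ proves the first claim. For the second, expand
\[
R^2=\sum_jV_j^2+\sum_j(R_{j-1}V_j+V_jR_{j-1}).
\]
The second sum contributes at most $4\Delta\tau\norm y^2$ to $y^\top R^2y$. The matrices $\cL_e$ for $e\in M_j$ have disjoint supports, so $V_j^2=\sum_{e\in M_j}\cL_e^2\preceq2\omega\sum_{e\in M_j}\cL_e$. Hence $\sum_jV_j^2\preceq2\omega\cL$.
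\end{proof}

\subsubsection*{Proof of Theorem~\ref{t:local}}

The running time and the number of nonzero signs are given by Lemmas~\ref{l:calls} and~\ref{l:degrees}. Let $x=D^{1/2}f$, $y=\Pi x$ and $z=x-y$. Then $x^\top\cL x=y^\top\cL y+z^\top\cL z$ and $\norm z^2\le2z^\top\cL z$. By Lemmas~\ref{l:growth} and~\ref{l:smooth},
\begin{align*}
|x^\top Rx|&\le|y^\top Ry|+\theta^{-1}\norm{Ry}^2+\theta\norm z^2+5\theta\norm z^2\\
&\le\frac{2\omega}\theta\,y^\top\cL y+12\theta\,z^\top\cL z+\frac{6\Delta\tau}\theta\norm y^2\\
&\le12\theta\,x^\top\cL x+N^{-\kappa}\norm x^2.
\end{align*}
By~\eqref{e:R}, this is the required inequality.\qed

\section{From Partial Coloring to Spectral Sparsification}

Section~\ref{s:bounded} removes the assumption of local sparsity and the additive error. Section~\ref{s:weights} removes the assumptions on degrees and weights, and Section~\ref{s:iterate} constructs the sparsifier.

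\subsection{Graphs of Bounded Degree}\label{s:bounded}

\begin{lemma}\label{l:bounded}
Let $J$ be a loopless multigraph with $m'\le N/2$ edges, weights in $[1,2]$, maximum degree at most $\Delta$, and at most $12m'/\Delta$ vertices. In $m'N^{O(\beta)}$ time one can find $x\in[-1,1]^{E(J)}$ with $\Omega(m')$ entries equal to $-1$ and error $13\theta$.
\end{lemma}

\begin{proof}
We first remove small dense subgraphs. For each vertex $u$ in turn, take the subgraph of the current graph induced by the ball of radius $k$ around $u$. Repeatedly peel from this subgraph a vertex of degree less than $\sqrt\Delta$. If anything remains, call it a \emph{piece} and delete its edges from the current graph. Each ball spans at most $\Delta^{k+1}=N^{O(\beta)}$ edges. Let $J'$ be the final graph.

We claim that $J'$ is locally sparse, by an orientation argument as in~\cite{Hay06}. Just after $u$ is processed, every edge left in its ball has a peeled endpoint. Orient it away from the endpoint that was peeled first. The out-degrees are less than $\sqrt\Delta$ and the in-degrees are at most $\Delta$. By the Schur test, the unweighted adjacency matrix of these edges has norm at most $2\Delta^{3/4}$. Every walk of length $k$ from $u$ in $J'$ uses only these edges, which proves the claim.

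\emph{Case 1: the pieces contain at least $m'/2$ edges.} A piece has minimum degree at least $\sqrt\Delta$. So Theorem~\ref{t:lwz} colors it with error $O(\Delta^{-1/4})\le\theta$ in $N^{O(\beta)}$ time. We combine these colorings and set $x=0$ on $J'$. The pieces are edge-disjoint, so $x$ has error $\theta$ in $J$.

\emph{Case 2: $J'$ has at least $m'/2$ edges.} Apply Theorem~\ref{t:decomp} with $r=\lceil1/\beta\rceil$ to $J'$, ignoring the weights. The parts contain at least $m'/4$ edges and have conductance at least $\phi=(\log N)^{-O(1/\beta^2)}$. Keep only the edges inside parts, and repeatedly delete vertices of degree less than $\Delta/96$. This loses at most $(12m'/\Delta)(\Delta/96)=m'/8$ edges.

The remaining graph $F$ has at least $m'/8$ edges. It is locally sparse because it is a subgraph of $J'$, and it has at most $6N/\Delta\le N/3$ vertices. Let $x$ be the output of Theorem~\ref{t:local} on $F$, extended by zero. After negating $x$ if necessary, at least $m'/32$ entries are $-1$.

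Fix $f$. Adding a constant to $f$ on each part changes neither $f^\top L_F(x)f$ nor $f^\top L_Ff$. Choose these constants by~\eqref{e:cheeger}, and call the shifted vector $\bar f$. Since the weights lie in $[1,2]$, we have $\bar f^\top D_F\bar f\le(4/\phi^2)f^\top L_Jf$. Theorem~\ref{t:local} applied to $\bar f$ gives
\[
|f^\top L_J(x)f|\le\big(12\theta+4N^{-\kappa}/\phi^2\big)f^\top L_Jf\le13\theta\cdot f^\top L_Jf,
\]
because $\theta\ge N^{-\kappa^2}$ and $N$ is large.
\end{proof}

\subsection{Graphs with Arbitrary Weights}\label{s:weights}

Let $G$ have $n$ vertices and $m\le n^2/2$ edges. Its $b$-th \emph{weight class} is $E_b=\{e:2^b\le w_e<2^{b+1}\}$. Each edge has two \emph{ends}. We collect the ends of each class into small groups that are close together in a spanning forest, and use the groups as new vertices.

\begin{lemma}[Grouping Ends]\label{l:weights}
Suppose $m\ge n\Delta^2$. In $O(m\log n)$ time one can construct a multigraph $J$ with edge set $E(G)$, possibly with loops, that has the following properties.
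\begin{enumerate}
\item Its weights $\tilde w_e$ lie in $[1,2]$, and each vertex contains at most $\Delta$ ends.
\item At most $6m/\Delta$ vertices are incident to an edge that is not a loop.
\item For every $f\in\R^{V(G)}$ there is $\tilde f\in\R^{V(J)}$ such that $\norm{\alpha-\tilde\alpha}\le8\Delta^{-1/2}\norm\alpha$. Here $\alpha(e)$ is $\sqrt{w_e}$ times the difference of $f$ across $e$ in $G$, and $\tilde\alpha(e)$ is $\sqrt{\tilde w_e}$ times the difference of $\tilde f$ across $e$ in $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be a maximum-weight spanning forest. For each nonempty class $E_b$, obtain $T_b$ from $T$ by deleting the edges of weight less than $2^b$ and contracting those of weight at least $n^42^b$. By maximality of $T$, the two ends of any edge of $E_b$ lie in the same component of $T_b$. For $e\in T$ put $\mu_{b,e}=\sqrt{2^b/w_e}$.

For each component of $T_b$ that contains an end of $E_b$, list the steps of an Euler tour, which traverses each edge twice. Insert each end of $E_b$ into this list at the first visit to its vertex. An end has length $1/\Delta$, and a step along $e$ has length $\min\{1,\Delta\mu_{b,e}\}$. The \emph{position} of an end is the total length of the items before it. A \emph{group} consists of all the ends in one list whose positions have a given integer part.

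The vertices of $J$ are the groups. An edge $e\in E_b$ joins the groups of its two ends and has weight $\tilde w_e=w_e/2^b$. A group contains at most $\Delta$ ends, which proves (1). To bound the time, process the classes in decreasing order and contract with a union--find structure. Each edge of $T$ belongs to $O(\log n)$ of the forests $T_b$, so the total time is $O(m\log n)$.

Fix $e\in T$. As $b$ decreases from $\lfloor\log_2w_e\rfloor$, the numbers $\mu_{b,e}\le1$ decrease geometrically with ratio $2^{-1/2}$. At most $2\log_2\Delta+1$ of them are at least $1/\Delta$, and
\begin{equation}\label{e:geom}
\sum_{b:\ \mu_{b,e}<1/\Delta}\mu_{b,e}\le3.5/\Delta.
\end{equation}
So the total length of all lists is at most $2m/\Delta+2n(2\log_2\Delta+4.5)\le3m/\Delta$. A list of length $\lambda$ has at most $\lceil\lambda\rceil$ groups. If it gives rise to an edge that is not a loop, it has at least two groups, so $\lambda>1$ and $\lceil\lambda\rceil\le2\lambda$. This proves (2).

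For a group $Q$ of class $b$, let $r_Q\in V(G)$ be the vertex of its first end, and set $\tilde f(Q)=2^{b/2}f(r_Q)$. Let $I_Q$ be the set of steps between the first and the last end of $Q$. These steps have total length less than $1$, so $\sum_{e\in I_Q}\mu_{b,e}<1/\Delta$.

Consider an end of $Q$ at a vertex $u$. Each edge on the path in $T$ from $r_Q$ to $u$ either occurs in $I_Q$ or was contracted. There are at most $n$ contracted edges, and they have $\mu_{b,e}\le n^{-2}$. Since $2^{b/2}|f(u)-f(r_Q)|$ is at most the sum of $\mu_{b,e}|\alpha(e)|$ along this path, Cauchy--Schwarz gives
\[
2^b(f(u)-f(r_Q))^2\le\frac2\Delta\sum_{e\in I_Q}\mu_{b,e}\,\alpha(e)^2+\frac2{n^3}\norm\alpha^2.
\]
We sum this over all $2m\le n^2$ ends. Each group has at most $\Delta$ ends, and for each $b$ an edge of $T$ occurs at most twice among the sets $I_Q$. By~\eqref{e:geom}, the total is at most $(14/\Delta+2/n)\norm\alpha^2\le(16/\Delta)\norm\alpha^2$. Finally, $(\alpha(e)-\tilde\alpha(e))^2$ is at most $4$ times the sum of the terms for the two ends of $e$. This proves (3).
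\end{proof}

\subsubsection*{Proof of Theorem~\ref{t:coloring}}

Let $\beta$ be a sufficiently small constant multiple of $\gamma$. Set $N=n^2$ and $\Delta=\lfloor(m/n)^\kappa\rfloor$. Then $\Delta\le N^\kappa$ and $m\ge n\Delta^2$, and $\Delta\ge\Delta_0$ once $K_\gamma$ is large enough. Construct $J$ by Lemma~\ref{l:weights}.

If at least half of the edges of $J$ are loops, set $x=-1$ on the loops and $x=0$ elsewhere. Otherwise discard the loops and then the isolated vertices. This leaves $m'\ge m/2$ edges and at most $12m'/\Delta$ vertices. We take $x$ from Lemma~\ref{l:bounded} and set $x=0$ on the loops. In both cases $x$ has $\Omega(m)$ entries equal to $-1$. Since $\tilde\alpha$ vanishes on loops, in both cases we also have $|\sum_ex(e)\tilde\alpha(e)^2|\le13\theta\norm{\tilde\alpha}^2$.

Now $\norm\alpha^2=f^\top L_Gf$ and $\norm{\tilde\alpha}\le2\norm\alpha$. Using $|x(e)|\le1$,
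\[
|f^\top L_G(x)f|=\Big|\sum_ex(e)\alpha(e)^2\Big|\le13\theta\norm{\tilde\alpha}^2+\norm{\alpha-\tilde\alpha}\norm{\alpha+\tilde\alpha}\le(52\theta+24\Delta^{-1/2})\norm\alpha^2.
\]
So the error is $O(\theta)=O((n/m)^{\kappa^2})$, and we take $c_\gamma=\kappa^2=2^{-O(1/\gamma)}$. The running time is $mN^{O(\beta)}=O_\gamma(mn^\gamma)$.\qed

\subsection{Linear-Sized Sparsifiers}\label{s:iterate}

The last step is the iteration of Reis and Rothvoss~\cite{RR20}.

\subsubsection*{Proof of Theorem~\ref{t:main}}

Let $K\ge K_\gamma$ be a threshold to be chosen. While the current graph has more than $Kn$ edges, compute $x$ by Theorem~\ref{t:coloring}, multiply each $w_e$ by $1+x(e)$, and discard the edges of weight zero. The numbers of edges $m_0,m_1,\dots$ decrease geometrically, so the total time is $O_\gamma(mn^\gamma)$.

Round $i$ changes the Laplacian by a factor within $1\pm\eta_i$, where $\eta_i=O((n/m_i)^{c_\gamma})$. Every round has $m_i>Kn$, so $\sum_i\eta_i=O(K^{-c_\gamma}/c_\gamma)$. This sum is at most $\eps/2$ for a suitable $K=O_\gamma(\eps^{-1/c_\gamma})$. Then $\prod_i(1-\eta_i)\ge1-\eps$ and $\prod_i(1+\eta_i)\le1+\eps$, so the final graph is an $\eps$-spectral sparsifier with at most $Kn$ edges.\qed

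\subsubsection*{Proof of Corollary~\ref{c:almost}}

The algorithm of Theorem~\ref{t:main} is uniform in its parameter, and its constants are computable. Run it first with accuracy $\eps/3$ and a parameter $\gamma(n)$ that tends to zero. We let $\gamma(n)$ decrease so slowly that, for large $n$, the time is at most $mn^{\gamma(n)}\log n$ and the output has at most $n\log n$ edges. Then run it on this output with accuracy $\eps/3$ and the fixed parameter $\gamma/2$.\qed

\begin{remark}
The sparsifier can be made to approximate the unsigned Laplacian $\sum_{uv}w_{uv}(\one_u+\one_v)(\one_u+\one_v)^\top$ as well. In each round, greedily find a bipartite subgraph that contains half of the edges, and color only this subgraph. Its two Laplacians are conjugate by a diagonal sign matrix, so the same error bound holds for both.
\end{remark}

\section*{Concluding Remarks}

We have shown that for fixed accuracy, linear-sized sparsifiers can be found deterministically in time arbitrarily close to linear in the exponent. The main tool is a way to impose conditions on an eigenspace through a sparse filter, instead of through test vectors.

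Three questions remain open. The first is to reach $O(n/\eps^2)$ edges in the same time. This would need $\theta\approx\Delta^{-1/2}$ in Section~\ref{s:local}, where the loss $\theta^{-2k}$ from filtering exceeds the gain from Theorem~\ref{t:spread}. The second is to replace $n^\gamma$ by a polylogarithmic factor. The third is to preserve degrees exactly, as required for the unit-circle and singular-value sparsifiers of~\cite{LWZ25} and the Eulerian sparsifiers of~\cite{PSZZ26}.

\begin{thebibliography}{PSZZ26}

\bibitem[BSS12]{BSS12} J.~Batson, D.~Spielman, N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 2012.

\bibitem[BK15]{BK15} A.~Bencz\'ur, D.~Karger. Randomized approximation schemes for cuts and flows in capacitated graphs. \emph{SIAM J. Comput.}, 2015.

\bibitem[BL06]{BL06} Y.~Bilu, N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 2006.

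\bibitem[BKW03]{BKW03} A.~Blum, A.~Kalai, H.~Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. \emph{J. ACM}, 2003.

\bibitem[CGL+20]{CGL20} J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng, T.~Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. \emph{FOCS}, 2020. arXiv:1910.08025.

\bibitem[EJ26]{EJ26} E.~Ezeunala, H.~Jiang. Kadison--Singer in deterministic polynomial time. arXiv:2609.17266.

\bibitem[Hay06]{Hay06} T.~Hayes. A simple condition implying rapid mixing of single-site dynamics on spin systems. \emph{FOCS}, 2006.

\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial, A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 2006.

\bibitem[JSS26]{JSS26} A.~Jadbabaie, A.~Saberi, S.~Sra. Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time. arXiv:2609.23855.

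\bibitem[JRT24]{JRT24} A.~Jambulapati, V.~Reis, K.~Tian. Linear-sized sparsifiers via near-linear time discrepancy theory. \emph{SODA}, 2024.

\bibitem[Kat26]{Kat26} T.~Kathuria. A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison--Singer conjecture. arXiv:2609.18913.

\bibitem[LWZ25]{LWZ25} L.~C. Lau, R.~Wang, H.~Zhou. Spectral sparsification by deterministic discrepancy walk. \emph{SOSA}, 2025.

\bibitem[LS17]{LS17} Y.~T. Lee, H.~Sun. An SDP-based algorithm for linear-sized spectral sparsification. \emph{STOC}, 2017.

\bibitem[LV26]{LV26} J.~Li, T.~Vaughn. Deterministic spectral sparsification in almost-linear time for dense graphs. arXiv:2608.13910.

\bibitem[MOP20]{MOP20} S.~Mohanty, R.~O'Donnell, P.~Paredes. Explicit near-Ramanujan graphs of every degree. \emph{STOC}, 2020.

\bibitem[PSZZ26]{PSZZ26} R.~Peng, S.~Sachdeva, P.~Zhang, Y.~Zhao. Nested effective resistance partitions and Eulerian sparsification. arXiv:2612.03239.

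\bibitem[Rag88]{Rag88} P.~Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. \emph{J. Comput. Syst. Sci.}, 1988.

\bibitem[RR20]{RR20} V.~Reis, T.~Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. \emph{SODA}, 2020.

\bibitem[RV05]{RV05} E.~Rozenman, S.~Vadhan. Derandomized squaring of graphs. \emph{RANDOM}, 2005.

\bibitem[SS11]{SS11} D.~Spielman, N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 2011.

\bibitem[ST11]{ST11} D.~Spielman, S.-H. Teng. Spectral sparsification of graphs. \emph{SIAM J. Comput.}, 2011.

\bibitem[Vau26]{Vau26} T.~Vaughn. Linear-size spectral sparsification by sign descent. arXiv:2611.27907.

\bibitem[Wag02]{Wag02} D.~Wagner. A generalized birthday problem. \emph{CRYPTO}, 2002.

\end{thebibliography}

\appendix
\section{Proofs of Lemmas~\ref{l:balance} and~\ref{l:split}}\label{a:proofs}

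\begin{proof}[Proof of Lemma~\ref{l:balance}]
Discard the zero vectors and scale the others so that $\norm{y_j}_2=\frac12$. We fix the signs one at a time and track
\[
\Phi=\sum_j\Big(\prod_{i\text{ fixed}}(1+s_iy_j(i))+\prod_{i\text{ fixed}}(1-s_iy_j(i))\Big).
\]
Initially $\Phi\le2M$. Fixing $s_i$ changes $\Phi$ by $s_i$ times a quantity that involves only the vectors with $y_j(i)\ne0$. So we can choose $s_i$ without increasing $\Phi$, in total time $O(m+M)$.

All the products are positive, and $1+z\ge e^{z-z^2}$ for $|z|\le\frac12$. At the end we therefore have $\exp(|\langle y_j,s\rangle|-\frac14)\le2M$. Hence $|\langle y_j,s\rangle|\le\ln(2M)+\frac14\le B\norm{y_j}_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:split}]
We perform $\log_2t$ rounds. In each round, apply Lemma~\ref{l:balance} to the restrictions of the $y_j$ to the current classes, and split every class according to the signs.

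Fix $j$ and put $a=\Lambda_j/(2B^2t)$. If $y_j$ has sum $z$ on a class, then its restriction to that class has $\ell_2$-norm at most $\sqrt{az}$. So its sum $z'$ on either half satisfies $z'\le(z+B\sqrt{az})/2$, which implies $\sqrt{z'}\le(\sqrt z+B\sqrt a/2)/\sqrt2$. After all the rounds, the sum $z$ on any class satisfies
\[
\sqrt z\le\sqrt{\Lambda_j/t}+\frac{1+\sqrt2}2\,B\sqrt a\le2\sqrt{\Lambda_j/t}.\qedhere
\]
\end{proof}

\end{document}
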